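# Basins of hyperbolic attractors are dense for $C^1$-generic surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a $C^1$-generic diffeomorphism of a closed surface, the basins of the hyperbolic attractors form an open dense set. No assumption is made on the number of sinks. This answers a question going back to Thom in the only dimension where it was open. The main tool is an asymptotic closing lemma, valid in every dimension: if $\omega(x)$ carries a non-atomic ergodic measure with no positive Lyapunov exponent, then a $C^1$-small perturbation puts $x$ in the basin of a sink.

## 1. Introduction

Let $M$ be a closed Riemannian manifold. An *attractor* of $f\in\mathrm{Diff}^1(M)$ is a transitive set $\bigcap_{n\ge0}f^n(N)$, where $N$ is compact and $f(N)\subset\operatorname{int}N$. Its *basin* is the open set of points whose $\omega$-limit set it contains. A *sink* is a hyperbolic attracting periodic orbit, and sinks count as hyperbolic attractors.

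Thom conjectured that most orbits of most systems converge to attractors [PP, Problem 26]. In the $C^1$-generic setting the question reads as follows; see [BC] and [BDV, Problem 10.35].

> For a $C^1$-generic diffeomorphism, is the union of the basins of the attractors dense?

### Previous results

* The answer is yes on the circle. It is no on every manifold of dimension at least three, by Bonatti, Li and Yang [BLY].
* In any dimension, generic points converge to *quasi-attractors*, which need not be attractors [MP, BC].
* The answer is yes far from homoclinic tangencies and heterodimensional cycles. This is due to Pujals and Sambarino [PS] on surfaces and to Crovisier and Pujals [CP] in general.
* On surfaces the answer is yes **if there are finitely many sinks**, and the basins then have full volume. This is Araújo's theorem [A]; see also [Po2]. Arbieto, Morales and Santiago [AMS] extended it to nonsingular three-dimensional flows, and Morales [Mo] treated flows with singularities.
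* Potrie [Po1] proved that, generically on surfaces, a Lyapunov stable homoclinic class with a dissipative periodic point is a hyperbolic attractor. If there are finitely many sources, generic points therefore converge to hyperbolic attractors or to aperiodic classes [Po2].

On surfaces it remained possible that the generic points of an open set converge to aperiodic classes, or to homoclinic classes without dissipative periodic points. Smale's conjecture on the $C^1$-density of hyperbolicity on surfaces would exclude this, but that conjecture is open.

### New results

**Theorem A.** *Let $M$ be a closed surface. For every $f$ in a residual subset of $\mathrm{Diff}^1(M)$, the union of the basins of the hyperbolic attractors of $f$ is open and dense in $M$.*

For such $f$, the stable manifolds of periodic orbits have dense union. The set of all points converging to chain recurrence classes other than hyperbolic attractors is nowhere dense. Theorem A also answers, for surfaces, the question in [C, §2.3] whether the basins of essential attractors are dense.

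**Theorem B.** *Let $M$ have any dimension, and let $f\in\mathrm{Diff}^1(M)$ and $x\in M$. Suppose that $\omega(x)$ supports a non-atomic ergodic measure $\mu$ with no positive Lyapunov exponent. Then there are diffeomorphisms arbitrarily $C^1$-close to $f$ for which $x$ lies in the basin of a sink.*

Mañé's ergodic closing lemma [Ma] and Franks' lemma already give a sink near the support of $\mu$. What is new is that the sink attracts the prescribed point $x$.

**Corollary C.** *In any dimension, a $C^1$-generic $f$ has the following property. If $x$ is not in the closure of the union of the basins of the sinks, then every ergodic measure on $\omega(x)$ has a positive Lyapunov exponent.*

We do not prove that the basins in Theorem A have full volume, or that the attractors are finite in number.

### Method

We use the idea of [A] as developed in [AMS]. Volume cannot grow exponentially along Lebesgue-typical orbits, so these orbits accumulate on measures that can be closed into dissipative periodic orbits. If no new sink can be created, the limits of dissipative saddles carry a dominated splitting, and $C^2$ theory applies to smooth approximations.

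We replace the hypothesis "no new sink can be created" by "no sink can be made to attract a point of a given open set $U$". Every perturbation must then keep track of an orbit starting in $U$. Theorem B does this for measures with a zero exponent.

## 2. Tools

A diffeomorphism $h$ is *$\varepsilon$-small* if its 1-jet is everywhere $\varepsilon$-close to that of the identity. A composition of $\varepsilon$-small maps with disjoint supports is $\varepsilon$-small. For $z$ near $p$, put
$$H_p^b(z)=\exp_p(b\exp_p^{-1}z).$$
We use two elementary perturbations supported in a small ball $B(p,R)$.

* A *push* sends $p$ to $p'$. It has $C^1$-size $O(\operatorname{dist}(p,p')/R)$.
* A *radial contraction with factor $1-c$* has the form $z\mapsto H_p^{b(z)}(z)$, with $1-c\le b\le1$ and $b=1-c$ near $p$. It has $C^1$-size $O(c)$.

An invariant splitting $E\oplus F$ is *$m$-dominated* if $|Df^mu|\le\frac12|Df^mv|$ for all unit vectors $u\in E_z$, $v\in F_z$. Besides standard hyperbolic and ergodic theory, we use the following results.

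**(T1) Connecting lemma** (Hayashi [H], in the form of [BC, Théorème 2.1]; see also [AC, §3]). *Given $f$ and $\varepsilon>0$, there are $L\ge1$, $\rho>1$ and $\delta_0>0$ with the following property.*

*Let $B_i=B(z_i,\delta_i)$, $\delta_i\le\delta_0$, be finitely many balls such that all the sets $f^k(B_i)$, $0\le k\le L$, are pairwise disjoint. Let $\Delta$ be their union, and let $g$ be a diffeomorphism equal to $f$ on $\Delta$. Let $a_0,\dots,a_n$ be points with $a_0,a_n\notin\Delta$. Suppose that for each $t$, the points $a_t$ and $g^{-1}(a_{t+1})$ are equal or lie in the same ball $B(z_i,\delta_i/\rho)$.*

*Then there is an $\varepsilon$-small $h$ supported in $\Delta$ such that $a_n$ is in the forward orbit of $a_0$ under $g\circ h$.*

In [BC] this is phrased with tiled cubes, called perturbation boxes, in charts covering $M$. To get the form above, take a finite subcover and place in $B_i$ a cube whose central tile contains $B(z_i,\delta_i/\rho)$. The property of being a perturbation box depends only on $f|_\Delta$.

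**(T2)** (Katok [K]; see [BCS, §2].) *Let $\mu$ be a non-atomic ergodic measure of a $C^2$ surface diffeomorphism, with one positive and one negative exponent. Then $\mu$ is a limit of invariant measures on saddle orbits whose homoclinic classes contain $\operatorname{supp}\mu$.*

**(T3)** ([PS, Theorem B].) *Let $g$ be a $C^2$ surface diffeomorphism. Let $X\subset\Omega(g)$ be a compact invariant set with a dominated splitting, all of whose periodic points are hyperbolic saddles. Then $X$ is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles whose return maps are conjugate to irrational rotations.*

**(T4)** ([BGV], after [Ma].) *Given $\Lambda,\delta>0$, there are $m$ and $\pi_0$ with the following property. Let $A_0,\dots,A_{\pi-1}$, $\pi\ge\pi_0$, be a cyclic sequence of isomorphisms of Euclidean planes with $\|A_i^{\pm1}\|\le e^\Lambda$ and no $m$-dominated splitting. Then there are $\tilde A_i$ with $\|\tilde A_i-A_i\|<\delta$ whose product has eigenvalues of equal modulus.*

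**(T5)** (Bowen and Ruelle [BR].) *A hyperbolic basic set of a $C^2$ diffeomorphism whose stable set has positive volume is an attractor.*

**(T6)** ([BC].) *The homoclinic classes of a $C^1$-generic diffeomorphism are chain recurrence classes.*

## 3. Three lemmas

In Sections 3 and 4, $f$ and $\mu$ are as in Theorem B. Fix $\Lambda\ge1$ with $\|Df^{\pm1}\|\le e^\Lambda$, and put $d=\dim M$. We write $|\cdot|$ for the Riemannian norm and $y_k=f^k(y)$.

The first lemma selects a return with two properties. No earlier return comes nearly as close, and the points of the orbit segment stay well separated.

**Lemma 1.** *For every $\alpha>0$ there are $\theta\in(0,1)$ and a set $Y$ with $\mu(Y)>0$ such that the following holds. Let $y\in Y$, let $\|\cdot\|\le|\cdot|$ be any norm on $T_yM$, and put $B_*(r)=\exp_y\{v:\|v\|\le r\}$. Then there are arbitrarily small $r>0$, each with an integer $j\ge1$, such that*

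1. *$y_j\in B_*(r)$, and $y_l\notin B_*((1+\theta)r)$ for $0<l<j$;*
2. *$\operatorname{dist}(y_k,y_l)\ge\frac r4e^{-\alpha k}$ for $0\le k<l\le j$.*

*Proof.* We consider only recurrent non-periodic points, which have full measure.

*Separation.* Put
$$s_n(y)=\min_{1\le m\le n}\operatorname{dist}(y,y_m),\qquad P_n=\{y: s_n(y_k)\ge e^{-\alpha k}s_n(y)\ \text{for all }k\ge0\}.$$
The function $\psi=\log s_n\circ f-\log s_n$ satisfies $|\psi|\le\Lambda$. Its Birkhoff averages tend to zero in measure, so $\int\psi\,d\mu=0$. The maximal ergodic theorem for $-\psi-\alpha$ gives $\int_{M\setminus P_n}(\psi+\alpha)\,d\mu\le0$. Hence, for all $n$,
$$\mu(P_n)\ge\frac{\alpha}{\Lambda+\alpha}=:3a.\tag{1}$$

*An empty shell.* Fix a chart, a norm $\|\cdot\|$ on $\mathbb R^d$, and a large integer $q$. For $y$ in the chart, let $t_n(y)$ be the least value of $\|y_m-y\|$ over those $1\le m\le n$ with $y_m$ in the chart. By recurrence, $t_n(y)\to0$. Call $y$ *$n$-crowded* if each of the shells
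$$\Big\{z:\ 1+\tfrac{i-1}q<\frac{\|z-y\|}{t_n(y)}\le1+\tfrac iq\Big\},\qquad1\le i\le q,$$
contains one of $y_1,\dots,y_n$. We claim that for every compact set $K$ in the chart,
$$\limsup_{n\to\infty}\mu\{y\in K: y\text{ is }n\text{-crowded}\}\le C_d\frac{\log q}q\,\mu(K).\tag{2}$$
Here $C_d$, and the required lower bound on $q$, depend only on $d$.

Choose linear coordinates with $|v|_\infty\le\|v\|\le d|v|_\infty$, using an Auerbach basis. Let $G$ be an open neighbourhood of $K$ in the chart. Let $Z_n$ be the set of $n$-crowded $y\in K$ whose closed ball of radius $2t_n(y)$ lies in $G$. For a non-periodic orbit $(z_k)$, put $X=\{z_0,\dots,z_{2n-1}\}\cap G$.

Let $N_\ell$ be the number of dyadic cubes of side $2^{-\ell}$ that meet $X$, and put $p=\lceil\log_2(dq)\rceil$. Call a cube of side $2^{-\ell}$ *rich* if at least $q/(2\cdot9^d)$ of its dyadic subcubes of side $2^{-\ell-p}$ meet $X$. Since
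$$\sum_\ell(N_{\ell+p}-N_\ell)\le p\,\#X,$$
there are at most $C_d(p/q)\#X$ rich cubes, counting all sizes.

Suppose $k<n$ and $z_k\in Z_n$. Define its level $\ell$ by $2^{-\ell}\le t_n(z_k)<2^{1-\ell}$. Points chosen from alternate shells lie in at least $q/2$ distinct cubes of side $2^{-\ell-p}$. They lie in at most $9^d$ cubes of side $2^{-\ell}$. One of the latter is rich, and we assign it to $z_k$.

If $k<k'<n$, then $\|z_k-z_{k'}\|\ge t_n(z_k)$. So points of level $\ell$ are $2^{-\ell}$-separated, and each rich cube is assigned at most $C_d$ times. Consequently
$$\#\{0\le k<n:z_k\in Z_n\}\le C_d\frac{\log q}q\,\#X.$$
Integrating over $z_0$ gives $\mu(Z_n)\le2C_d\frac{\log q}q\mu(G)$. Let $n\to\infty$ and then shrink $G$ to $K$. This proves (2).

*Conclusion.* Fix $q$ with $C_d\log q/q<a$, and put $\theta=1/(4q)$. Let $\beta$ run over the pairs consisting of a chart from a finite atlas and a norm from a countable dense family. Let $G_n^\beta$ be the set of $y\in P_n$ in that chart for which $t_n(y)$ is defined and $y$ is not $n$-crowded. Let $Y_\beta$ be the set of points of the chart that lie in only finitely many $G_n^\beta$.

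Suppose $\bigcup_\beta Y_\beta$ has full measure. Choose finitely many disjoint compact sets $K_\beta\subset Y_\beta$ of total measure greater than $1-a$. By (1) and (2), the set $\bigcup_\beta(K_\beta\cap G_n^\beta)$ has measure at least $a$ for all large $n$. Some point then belongs to infinitely many of these sets, a contradiction. So the set $Y$ of recurrent non-periodic points outside $\bigcup_\beta Y_\beta$ has positive measure.

Given $y\in Y$ and a norm on $T_yM$, choose $\beta$ whose norm approximates it closely at $y$. For infinitely many $n$, we have $y\in P_n$ and one shell is empty. Let $r_0\in[t_n(y),2t_n(y))$ be its inner radius. Let $j\le n$ be the first return time to the closed $\beta$-ball of radius $r_0$. There is no earlier return to the ball of radius $(1+2\theta)r_0$.

If the approximation is close enough and $n$ is large, item 1 follows with $r$ slightly larger than $r_0$. Since $\|\cdot\|\le|\cdot|$, we also have $r\le4s_n(y)$. Item 2 follows from $\operatorname{dist}(y_k,y_l)\ge s_n(y_k)\ge e^{-\alpha k}s_n(y)$. ∎

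The next lemma is a form of Pugh's algebraic lemma [Pu]. We prove the version we need.

**Lemma 2.** *Let $|\cdot|_1,|\cdot|_2,\dots$ be Euclidean norms on a finite-dimensional space $Q\neq0$, and let $0<\eta<1$. There are a norm $\|\cdot\|$ on $Q$ and an integer $m$ with the following property. Put $\sigma_i=\min_{\|v\|=1}|v|_i$. For every $w$ with $\|w\|\le1$, there is a sequence $w=w_1,\dots,w_{m+1}=0$ with*
$$\|w_i\|\le1+\eta,\qquad|w_{i+1}-w_i|_i\le\eta\sigma_i.$$

*Proof.* We use induction on $\dim Q$. In dimension one, divide the segment $[w,0]$ into equal parts.

In general, fix an auxiliary Euclidean norm $|\cdot|_0$. Let $e_i$ minimize $|\cdot|_i$ on its unit sphere. Let $e$ be an accumulation point of $(e_i)$, and put $Q'=e^\perp$. For $e'$ near $e$, give $Q'$ the quotient norms $\min_t|u+te'|_i$.

Apply the induction hypothesis with $e'=e$ and $\eta/2$, obtaining $\|\cdot\|'$ and $m'$. By continuity, the same sequences satisfy the step bounds with $\eta$ for all $e'$ near $e$. Define
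$$\|u+te'\|=\max(\|u\|',|t|/R).$$
Lift the $i$-th step in $Q'$ to its shortest representative in $Q$ for $|\cdot|_i$. These $m'$ steps change $t$ by a bounded amount. Fix $R$ so large, uniformly for $e'$ near $e$, that this amount is at most $\eta R/2$ and that $\sigma_i$ is at least its quotient counterpart for $i\le m'$. The lifted steps then satisfy the required bounds. They carry $w$ to a vector $te'$ with $|t|\le(1+\eta/2)R$.

There is $b>0$, independent of $i$ and $e'$, with $\sigma_i\ge b|e_i|_i$. Fix $n>2R/(b\eta)$. Choose indices $m'<i_1<\dots<i_n$ with all $e_{i_k}$ very close to $e$, and now let $e'$ be their average. At time $i_k$ subtract $(t/n)e_{i_k}$, and at other times do nothing. These steps have the allowed size and end at $0$. The intermediate points are within $\eta/2$ of the segment $[0,te']$ if the $e_{i_k}$ are close enough to $e$. ∎

**Lemma 3.** *For every $\alpha>0$ there are a continuous function $\varphi$ with $\int\varphi\,d\mu=\alpha$ and constants $\varepsilon_0>0$, $C_0\ge1$ with the following property. Let $g_1=f\circ h$ with $h$ $\varepsilon_0$-small, and let $(p_i)$ be an orbit of $g_1$. Let $z_i$ be points and put $u_i=\operatorname{dist}(z_i,p_i)$. Suppose that for $t\le i<t'$ there are $b_i\in[\frac12,1]$ with*
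$$u_i\le\varepsilon_0,\qquad\operatorname{dist}\big(g_1^{-1}(z_{i+1}),H_{p_i}^{b_i}(z_i)\big)\le\varepsilon_0u_i.$$
*Then*
$$u_{t'}\le C_0\,u_t\prod_{t\le i<t'}b_ie^{\varphi(p_i)}.$$

*Proof.* Since $\mu$ has no positive exponent, there is $N$ such that $\frac1N\log(2\|Df^N\|)$ has integral less than $\alpha$. Add a positive constant to this function to obtain $\varphi$.

If $\varepsilon_0$ is small, uniform continuity of $Df$ gives
$$u_{i+N}\le2\|Df^N(p_i)\|\,b_i\cdots b_{i+N-1}\,u_i.$$
We may assume $u_t>0$. The numbers $a_i=\log u_i-\sum_{t\le l<i}\log b_l$ satisfy $a_{i+N}-a_i\le N\varphi(p_i)$, and $a_{i+1}-a_i$ is uniformly bounded above. Sum the first inequality over $t\le i\le t'-N$ and divide by $N$. This gives $a_{t'}-a_t\le\sum_{t\le i<t'}\varphi(p_i)+\log C_0$. ∎

## 4. Proof of Theorem B

We close a typical orbit of $\mu$ and make it a sink. The perturbation is supported in balls that are very small compared with the spacing of the closed orbit. The orbit of $x$ is unchanged until it first enters one of these balls. It is then so close to a single periodic point that (T1) can move it inwards without touching the periodic orbit.

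### Step 0. Choice of constants

Fix $\varepsilon>0$, and take $L,\rho,\delta_0$ from (T1). Choose $0<c<1/(4\rho)$ such that radial contractions with factor $1-c$ are $\varepsilon$-small.

Choose an open set $V$ with $\mu(V)>0$ such that $\overline V,\dots,f^{L+1}(\overline V)$ are pairwise disjoint. Put
$$\Gamma=\overline V\cup\dots\cup f^L(\overline V).$$
Among any $L+2$ consecutive points of an $f$-orbit, one lies outside $\Gamma$. Choose a continuous $\chi:M\to[1-c,1]$, equal to $1$ outside a compact subset of $V$, with
$$\kappa:=-\int\log\chi\,d\mu>0.$$
Since $\mu(V)\le1/(L+2)$, we have $(1-c)^{1/(L+2)}\le e^{-\kappa}$.

Let $E_z$ be the sum of the Oseledets spaces with negative exponents, and let $Q_z=T_zM/E_z$ with the quotient norm. An ergodic measure whose exponents are all negative is supported on a sink (see [Ar]), so $Q_z\ne0$. The cocycle $\bar Df$ induced on $Q$ has only zero exponents.

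Choose $\lambda>0$ such that all negative exponents are less than $-\lambda$. Choose an integer $D\ge2$ with $\lambda D\ge3\Lambda+\kappa+1$, and put
$$\alpha=\frac{\kappa}{100D}.$$
Take $\theta,Y$ from Lemma 1, and $\varphi,C_0$ and $\varepsilon_0\le\min(\varepsilon,1)$ from Lemma 3. Choose $K\ge1$ such that a push by a distance $s$ in a ball of radius $Ks$ is $\varepsilon_0$-small.

Let $P$ be the set of $z\notin\Gamma$ such that, for all $n\ge0$,
$$\sum_{i<n}(\varphi+\log\chi)(f^iz)\le W-(\kappa-2\alpha)n,\qquad\|(\bar Df^n(z))^{-1}\|\le e^{W+\alpha n}.\tag{3}$$
Fix $W>0$ so large that $\mu(P)>0$. Then fix $\eta>0$ with
$$800\,KC_0e^{2W+1}\eta\le\theta.\tag{4}$$

Choose $y\in Y\cap\operatorname{supp}\mu$ which is Birkhoff generic, is Oseledets regular, and visits $P$ infinitely often. Write $A_k=Df^k(y)$ and $\bar A_k=\bar Df^k(y)$.

Apply Lemma 2 to the norms $|\bar A_k\,\cdot\,|$ on $Q_y$, where $k$ runs over the times with $y_k\in P$. This gives a norm $\|\cdot\|'$ and a finite set $I$ of such times at which steps are made. After rescaling, $\|\cdot\|'\le|\cdot|$. For every $k\ge0$ put $\sigma_k=\min_{\|v\|'=1}|\bar A_kv|$. By (3),
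$$\sigma_t\ge e^{-W-\alpha(t-k)}\sigma_k\qquad(k\in I,\ t\ge k).\tag{5}$$

Let $T>\max I$ be a large integer. Choose an integer $S\in[DT,2DT]$ with $y_S\notin\Gamma$. Define a norm on $T_yM$ by
$$\|w\|=\max\big(\|\bar w\|',\,e^{-3\Lambda T}|w|\big),$$
where $\bar w$ is the class of $w$ in $Q_y$. It satisfies $\|\cdot\|\le|\cdot|$. For $k\le T$ and $T$ large, we have $\sigma_k\le e^{2\Lambda T}$ and $|A_kw|\ge e^{-\Lambda T}|w|$. Hence
$$|A_kw|\ge\sigma_k\|w\|\qquad(0\le k\le T).\tag{6}$$

Finally, take $r$ and $j$ from Lemma 1 for this norm.

**Order of limits.** We first fix $T$ large and then take $r$ small. As $r\to0$ we have $j\to\infty$. Below, $C$ denotes constants independent of $T$ and $r$, and $C_T$ denotes constants independent of $r$.

### Step 1. A periodic pseudo-orbit

Write $y_j=\exp_y(rw_0)$ with $\|w_0\|\le1$. We define vectors $w_k\in T_yM$ as follows.

* For $k\in I$, let $w_{k+1}-w_k$ be the lift of the corresponding step of Lemma 2 whose image under $A_k$ is orthogonal to $E_{y_k}$.
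* For the other $k<S$, let $w_{k+1}=w_k$.
* For $k>S$, let $w_k=0$.

The lifted steps have total length at most $C$. So $\|w_k\|\le1+\theta/2$ for all $k$, if $T$ is large. Moreover $w_S\in E_y$, and therefore
$$|A_Sw_S|\le Ce^{-\lambda DT+3\Lambda T}\le e^{-\kappa T}.$$
Put $J_k=\eta\sigma_k$ for $k\in I$, and $J_S=e^{-\kappa T}$. Define
$$p_k=f^k(\exp_y(rw_k)),\qquad0\le k\le j.$$
Then $p_k=y_k$ for $k>S$, and $p_j=p_0$. For $k\le S$ we have $p_k\to y_k$ as $r\to0$. We have $p_{k+1}=f(p_k)$ except possibly for $k\in I\cup\{S\}$, where
$$\operatorname{dist}(p_k,f^{-1}(p_{k+1}))\le2J_kr.$$

By Birkhoff's theorem at $y$, for $0\le t\le t'\le j$,
$$\sum_{t\le i<t'}\varphi(p_i)\le3\alpha t'+C,\qquad\sum_{t\le i<t'}\log\chi(p_i)\le-\kappa(t'-t)+2\alpha t'+C.\tag{7}$$
Here we used that replacing $p_i$ by $y_i$ changes these sums by $o(1)$ as $r\to0$.

### Step 2. Spacing

For $0\le k<j$ let $\ell_k=\min\{\operatorname{dist}(p_k,p_l):0\le l<j,\ l\ne k\}$. We claim that
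$$\ell_k\ge\tfrac14\theta\sigma_kr\quad(k\le T),\qquad\ell_k\ge r/C_T\quad(k\le S),\qquad\ell_k\ge\tfrac18re^{-\alpha k}\quad(k\ge S).\tag{8}$$

Let $k\le S$. Since $y$ is not periodic, the distances from $p_k$ to the other $p_l$ with $l\le S$ are bounded below as $r\to0$. If $l>S$, then $p_l=f^k(y_{l-k})$ and $y_{l-k}\notin B_*((1+\theta)r)$. On the other hand $f^{-k}(p_k)\in B_*((1+\theta/2)r)$. So, for small $r$,
$$\operatorname{dist}(p_k,p_l)\ge\tfrac14\theta r\min_{\|v\|=1}|A_kv|.$$
Together with (6), this proves the first two bounds.

For $k=S$, the third bound follows from item 2 of Lemma 1, because $\operatorname{dist}(p_S,y_S)\le2re^{-\kappa T}$ and $\alpha S\le\kappa T/50$.

Let $k>S$. Item 2 of Lemma 1 handles all $l>S$. For $l\le S$ we have $\operatorname{dist}(p_k,p_l)\ge r/C_T$, which suffices when $e^{\alpha k}\ge C_T$. For the finitely many remaining $k$, these distances are bounded below as $r\to0$. This proves (8). In particular, for small $r$,
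$$\ell_{\min}:=\min_k\ell_k\ge re^{-2\alpha j}.\tag{9}$$

### Step 3. The sink

For $k\in I\cup\{S\}$ consider the closed ball of radius $2KJ_kr$ about $p_k$. These balls are pairwise disjoint and miss $\Gamma$. By (4) and (8), each contains no other $p_l$. Let $h_1$ be the product of the pushes in these balls sending $p_k$ to $f^{-1}(p_{k+1})$. It is $\varepsilon_0$-small, and $O=\{p_0,\dots,p_{j-1}\}$ is a periodic orbit of $g_1=f\circ h_1$.

Let $F=\{k:S<k<j,\ p_k\notin\Gamma\}$. Let $h_2$ be the product of radial contractions with factor $1-c$ in the balls $B(p_k,R)$, $k\in F$. We take
$$R\le\min\big(re^{-\kappa j/2},\ \varepsilon_0\ell_{\min}/4\big)$$
so small that these balls miss $\Gamma$ and the previous balls. For every $k$ and every $z$ near $p_k$, one of the following holds:
$$h_2(z)=H^b_{p_k}(z)\ \text{ with }b\in[1-c,1],\qquad\text{or}\qquad\operatorname{dist}(h_2(z),z)\le\varepsilon_0\operatorname{dist}(z,p_k).\tag{10}$$

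Put $g=g_1\circ h_2$. Then $g=f$ on $\Gamma$. Lemma 3, applied to $g_1$-orbits starting near $p_0$, and (7) give $\|Dg_1^j(p_0)\|\le Ce^{3\alpha j}$. Since $\#F\ge j/(L+2)-C_T$, we obtain
$$\|Dg^j(p_0)\|=(1-c)^{\#F}\|Dg_1^j(p_0)\|\le C_Te^{(3\alpha-\kappa)j}<1.$$
Thus $O$ is a sink of $g$.

### Step 4. A pseudo-orbit from $x$ to the sink

Extend $p_t$ and $\ell_t$ periodically in $t$. Put $\chi_t=1$ if $(t\bmod j)\in[T,S)$, and $\chi_t=\chi(p_t)$ otherwise.

The points $p_k$ with $k\in F$ belong to $\operatorname{supp}\mu\subset\omega_f(x)$. So the $f$-orbit of $x$ enters one of the balls of Step 3. Until its first entrance, it is also the $g$-orbit of $x$. Let $p_{t_0}$, with $t_0\in I\cup\{S\}\cup F$, be the centre of the first ball entered, and let $z_{t_0}$ be the entrance point. For $t\ge t_0$ define
$$z_t'=H_{p_t}^{\chi_t}(z_t),\qquad z_{t+1}=g(z_t'),\qquad u_t=\operatorname{dist}(z_t,p_t).$$

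**Claim.** *For all $t\ge t_0$:*

* (a) $u_t\le C_Tr$;
* (b) $u_t\le\ell_t/100$ *whenever* $\chi_t<1$;
* (c) $u_{t+j}\le e^{-\kappa j/2}u_t$.

*Proof.* As long as the $u_t$ remain small, Lemma 3 applies with numbers $b_t\le\chi_t$. Indeed, if $\chi_t=1$ we use (10). If $\chi_t<1$, then $z_t'\in V$, where $h_2$ is the identity. All the bounds on $u_t$ obtained below are at most $C_Tr$, so the required smallness holds by induction on $t$.

By (7), for $t\le t'\le t+j$ and $j$ large,
$$u_{t'}\le e^{7\alpha j}u_t,\qquad u_{t+j}\le C_Te^{(5\alpha-\kappa)j}u_t\le e^{-\kappa j/2}u_t.$$
The second estimate is (c). Suppose that at some time
$$u_t\le re^{-\kappa j/2}.\tag{11}$$
From then on the distances are at most $re^{(7\alpha-\kappa/2)j}$. By (9), this gives (a) and (b) at all later times. If $t_0\in F$, then (11) holds at $t_0$ and we are done.

Suppose $t_0=k\in I$. Then $u_k\le2K\eta\sigma_kr$ and $y_k\in P$. For $k\le t\le T$, Lemma 3 together with (3), (5), (4) and (8) gives
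$$u_t\le2KC_0e^{W+1}e^{-(\kappa-2\alpha)(t-k)}\eta\sigma_kr\le\frac{\theta\sigma_tr}{400}\le\frac{\ell_t}{100}.$$
In particular $u_T\le Cre^{-(\kappa-2\alpha)T}$. For $T\le t<S$ we have $u_t\le C_Tr$, and (b) is vacuous. For $S\le t\le j$, Lemma 3 and (7) give
$$u_t\le Cr\exp\big(-\kappa T+7\alpha t-\kappa(t-S)\big).\tag{12}$$
If $t_0=S$, then $u_S\le2Kre^{-\kappa T}$, and (12) holds as well.

In both cases, for $S\le t<j$, (8) and (12) imply
$$u_t/\ell_t\le Ce^{-\kappa T+8\alpha S}\le Ce^{-\kappa T/2}\le\tfrac1{100},$$
since $T$ is large. At $t=j$, estimate (12) implies (11) when $j$ is large. ∎

### Step 5. Removing the jumps

If $u_{t_0}=0$, then $x\in O$ and we are done. Otherwise all $u_t$ are positive. By (c), some $z_{t_1}$ lies in the basin of $O$ for $g$.

For each $t\in[t_0,t_1)$ with $\chi_t<1$, put $B_t=B(z_t,u_t/2)$. By (a), this ball lies in $V$ and has radius less than $\delta_0$. By (b), its closure misses $O$. Also
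$$\operatorname{dist}(z_t,z_t')\le cu_t<u_t/(2\rho).$$

These balls are pairwise disjoint. Indeed, suppose $B_t$ meets $B_{t'}$ with $t<t'$. Then $\operatorname{dist}(p_t,p_{t'})\le3\max(u_t,u_{t'})$, so $p_t=p_{t'}$ by (b). Then (c) gives $u_{t'}\le u_t/10$. The two balls therefore lie in disjoint annuli about $p_t$, a contradiction.

Hence the sets $f^k(B_t)$, $0\le k\le L$, are pairwise disjoint. Their union $\Delta$ lies in $\Gamma$, where $g=f$. Since $O$ is $g$-invariant, $\overline\Delta$ misses $O$. Choose a forward $g$-invariant neighbourhood $\mathcal N$ of $O$, contained in its basin and disjoint from $\Delta$.

Follow the $g$-orbit of $x$ to $z_{t_0}$, then the points $z_t$ up to $z_{t_1}$, then the $g$-orbit of $z_{t_1}$ until it enters $\mathcal N$. If $x\notin\Delta$, then (T1) applies to this sequence. It gives an $\varepsilon$-small $h_3$ supported in $\Delta$ such that the orbit of $x$ under $g\circ h_3$ enters $\mathcal N$, and hence converges to the sink $O$. If $x\in\Delta$, then $x$ is within $C_Tr$ of $O$, and we take $h_3=\mathrm{id}$.

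The maps $h_1,h_2,h_3$ have disjoint supports, so $h=h_1\circ h_2\circ h_3$ is $\varepsilon$-small. In both cases, a point $x'$ within $C_Tr$ of $x$ lies in the basin of a sink of $f\circ h$. Conjugate $f\circ h$ by a diffeomorphism that sends $x'$ to $x$ and tends smoothly to the identity as $r\to0$. Since $\varepsilon$ was arbitrary, Theorem B follows. ∎

**Proof of Corollary C.** For $U$ in a countable basis of $M$, let $\mathcal O_U$ be the open set of diffeomorphisms having a sink whose basin meets $U$. A generic $f$ has only hyperbolic periodic orbits and lies on the boundary of no $\mathcal O_U$.

Suppose $\omega(x)$ carries an ergodic measure with no positive exponent. If the measure is atomic, it is supported on a sink, which attracts $x$. Otherwise Theorem B gives $f\in\overline{\mathcal O_U}$, and hence $f\in\mathcal O_U$, for every basis element $U\ni x$. ∎

## 5. Proof of Theorem A

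Let $M$ be a surface, and fix a non-empty open set $U\subset M$. The diffeomorphisms having a hyperbolic attractor whose basin meets $U$ form an open set. It suffices to prove that this set is dense, since we can then intersect over a countable basis.

Suppose it is not dense. Then there is a non-empty open set $\mathcal W\subset\mathrm{Diff}^1(M)$ such that
$$\text{for no }g\in\mathcal W\text{ does }U\text{ meet the basin of a hyperbolic attractor.}\tag{13}$$

Given $\gamma>0$, call a hyperbolic saddle orbit $O$ of $g$, of period $\pi$, *marked* if
$$W^s(O)\cap U\ne\emptyset\qquad\text{and}\qquad|\det Dg^\pi|<e^{\gamma\pi/2}\ \text{ on }O.$$

The next lemma localizes to $U$ the domination result of [AMS, §7]. The idea of turning a saddle into a sink while retaining an orbit of its stable manifold comes from Gourmelon [G] and Potrie [Po1]. We give a direct proof.

**Lemma 4.** *There are a non-empty open set $\mathcal V\subset\mathcal W$ and constants $\gamma,m,\pi_0$ such that every marked orbit of every $g\in\mathcal V$ satisfies:*

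1. *if its period is at least $\pi_0$, its exponents satisfy $\lambda^u\ge\gamma$ and $\lambda^s\le-\gamma/2$;*
2. *its splitting $E^s\oplus E^u$ is $m$-dominated.*

*Proof.* Let $\mathcal V$ be a small neighbourhood of a Kupka–Smale diffeomorphism in $\mathcal W$. All perturbations below have size $O(\gamma)$, with constants uniform on $\mathcal V$. They stay in $\mathcal W$ if $\gamma$ is small.

Choose $\delta\in(0,\gamma)$ such that a $\delta$-perturbation of any $Dg(z)$ changes $|\det|$ by a factor of at most $e^{\gamma/2}$. Take $m,\pi_0$ from (T4), and increase $\pi_0$ so that $e^{-\gamma\pi_0}\le10^{-4}$. Let $O=\{p_i\}$ be a marked orbit of period $\pi\ge\pi_0$. Put $A_i=Dg(p_i)$, and choose $x\in(W^s(O)\cap U)\setminus O$.

*Item 1.* Take $C^1$ charts at the points $p_i$, isometric at the origin, in which the local stable manifolds are straight. Compose $g$ with radial contractions in these charts, with factor $e^{-\gamma}$ and tiny supports. Call the result $g_1$. These contractions move points of the local stable curves along those curves towards $O$. Hence the $g_1$-orbit of $x$ still converges to $O$ along these curves.

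If $\lambda^u<\gamma$, then $O$ is a sink of $g_1$, contradicting (13). So $\lambda^u\ge\gamma$. The determinant bound gives $\lambda^s\le-\gamma/2$.

*Item 2.* Suppose the splitting is not $m$-dominated. Take $\tilde A_i$ from (T4), and put
$$A_i^s=e^{-\gamma}\big((1-s)A_i+s\tilde A_i\big),\qquad0\le s\le1.$$
The product over one period has determinant of modulus at most $e^{-\gamma\pi}\le10^{-4}$. Its spectral radius is at least $1$ for $s=0$ and at most $1/100$ for $s=1$. Let $s_*$ be the first parameter where the spectral radius equals $1/2$. For $s\in[0,s_*]$, the product has a simple real eigenvalue of modulus at most $1/100$. The corresponding invariant lines $E_i(s)$ depend continuously on $s$.

Choose a sequence $s_n$ that increases from $0$ to $s_*$ in very small steps and then stays constant. Let $z_0=\exp_{p_0}v_0$ be a far $g_1$-iterate of $x$, so that $v_0$ is tiny and nearly parallel to $E_0(0)$. Let $v_{n+1}$ be the orthogonal projection of $A_n^{s_n}v_n$ onto $E_{n+1}(s_{n+1})$, and put $z_n=\exp_{p_n}v_n$. If the steps are small enough and the iterate is far enough, then
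$$|v_{n+\pi}|\le|v_n|/10,\qquad|v_{n+1}-A_nv_n|=O(\gamma)|v_n|.$$
The balls $B(z_n,|v_n|/2)$ are then pairwise disjoint and miss $O$. They also miss the earlier iterates of $x$, because near $O$ those iterates approach $O$ by a factor of at least $50$ per period.

Franks' lemma gives an $O(\gamma)$-perturbation $g_2$ of $g_1$ that equals $A_i^{s_*}$ near $p_i$ in exponential charts. We choose its support to miss the orbit segment from $x$ to $z_0$. Then $O$ is a sink of $g_2$, and
$$\operatorname{dist}(z_n,g_2^{-1}(z_{n+1}))=O(\gamma)|v_n|.$$
This distance is zero for all large $n$. Pushes of size $O(\gamma)$ in finitely many of the balls make $(z_n)$ a true orbit. Then $x$ lies in the basin of the sink $O$, contradicting (13).

Finally, a Kupka–Smale diffeomorphism has finitely many orbits of period less than $\pi_0$, all hyperbolic. Shrinking $\mathcal V$ and replacing $m$ by a multiple gives item 2 for these periods too. ∎

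For $g\in\mathcal V$, let $\Sigma(g)$ be the closure of the union of the marked orbits. Marked orbits persist under perturbation, so $\Sigma$ is lower semicontinuous. Following the definition of dissipative presaddles in [AMS], put
$$\Sigma^*(g)=\{\lim q_n:\ q_n\in\Sigma(g_n),\ g_n\to g\}.$$
This set is compact and invariant, and it depends upper semicontinuously on $g$. It has an $m$-dominated splitting $E\oplus F$, because $m$-domination passes to limits. It contains no hyperbolic sink or source.

### Step 1. If $g\in\mathcal V$ is $C^2$ and Kupka–Smale, then $\Sigma^*(g)$ is hyperbolic

Apply (T3) to $\Sigma^*(g)\cap\Omega(g)$. Suppose it contains one of the periodic circles described there, and let $Z$ be the orbit of that circle. Then $Z$ is attracting or repelling. It carries a unique invariant probability measure, which has a zero exponent.

There are $g_n\to g$ and marked orbits $O_n$ of $g_n$ that accumulate on a point of $Z$. The set $Z$ has arbitrarily small trapping neighbourhoods for $g$ or for $g^{-1}$, so the whole orbits $O_n$ converge into $Z$. Their periods tend to infinity, and their invariant measures converge to the measure on $Z$. The dominated line bundles vary continuously with the point and the map, so the exponents converge too. This contradicts item 1 of Lemma 4.

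Hence $\Sigma^*(g)\cap\Omega(g)$ is hyperbolic, of saddle type. Every invariant measure on $\Sigma^*(g)$ therefore has negative exponent along $E$ and positive exponent along $F$. By compactness, $E$ is uniformly contracted and $F$ is uniformly expanded.

### Step 2. Hyperbolicity of the classes meeting $\Sigma^*$

We find a non-empty open set $\mathcal V'\subset\mathcal V$ such that, for $f\in\mathcal V'$, every chain recurrence class meeting $\Sigma^*(f)$ is hyperbolic.

By Step 1 and upper semicontinuity, $\Sigma^*$ is hyperbolic on a non-empty open subset of $\mathcal V$. In that subset choose a continuity point $g_0$ of $\Sigma$ that satisfies (T6). Both conditions are generic. Then $\Sigma(g_0)=\Sigma^*(g_0)$, and this set is hyperbolic.

The homoclinic class of a marked orbit $O$ is contained in $\Sigma(g_0)$. Indeed, the periodic orbits homoclinically related to $O$ that spend most of their time near $O$ are dense in the class. They satisfy the determinant bound, and their stable manifolds meet $U$ by the inclination lemma.

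Nearby periodic points of a hyperbolic set are homoclinically related. So $\Sigma(g_0)$ is a finite union of homoclinic classes. By (T6), it is a union of chain recurrence classes.

Now let $f_n\to g_0$, and let $X_n$ be a chain recurrence class of $f_n$ meeting $\Sigma^*(f_n)$. Any Hausdorff limit of the $X_n$ is chain transitive for $g_0$ and meets $\Sigma(g_0)$, so it is contained in $\Sigma(g_0)$. Thus $X_n$ is hyperbolic for large $n$. We may therefore take for $\mathcal V'$ a small neighbourhood of $g_0$.

### Step 3. The volume argument

Choose a $C^\infty$ Kupka–Smale diffeomorphism $f\in\mathcal V'$. As in [A, AMS], we use the identity
$$\int_M|\det Df^n|\,d\mathrm{vol}=\mathrm{vol}(M).$$
By Markov's inequality and the Borel–Cantelli lemma, almost every $x$ satisfies
$$\limsup_{n\to\infty}\tfrac1n\log|\det Df^n(x)|\le0.$$
Almost every $x$ also avoids the stable manifolds of the saddles, which form a countable union of curves. Fix $x\in U$ with both properties. We show that $\omega(x)$ lies in a hyperbolic chain recurrence class.

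Take a limit of the empirical measures of $x$. It has an ergodic component $\mu$, supported in $\omega(x)$, with $\int\log|\det Df|\,d\mu\le0$.

Suppose $\mu$ has no positive exponent. If $\mu$ is atomic, it is supported on a sink that attracts $x$. If it is not atomic, Theorem B puts $x$ in the basin of a sink for some map in $\mathcal W$. Both cases contradict (13). So $\mu$ has one positive and one negative exponent.

We now choose a saddle orbit $O$ of period $\pi$ with $|\det Df^\pi|<e^{\gamma\pi/2}$, and a non-periodic point $z\in\omega(x)\cap\overline{W^s(O)}$.

* If $\mu$ is not atomic, take $O$ from (T2), and let $z$ be any non-periodic point of $\operatorname{supp}\mu$.
* If $\mu$ is atomic, let $O$ be its support. Since $O\subset\omega(x)$ and $x\notin W^s(O)$, the set $\omega(x)$ contains a point $z\in W^s(O)\setminus O$.

In both cases $O$ and $\omega(x)$ lie in the same chain recurrence class.

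Replacing $z$ by an iterate, we may assume $x\notin\{z,\dots,f^L(z)\}$, where $L$ is given by (T1) for an arbitrary $\varepsilon>0$. Take a ball about $z$ so small that it and its first $L$ iterates are pairwise disjoint and miss both $x$ and a local stable manifold of $O$. Follow the orbit of $x$ until it is very close to $z$. Jump to a nearby point of $W^s(O)$, and continue into that local stable manifold.

By (T1), there is an $\varepsilon$-small $h$, equal to the identity near $O$, such that $x$ lies on the stable manifold of $O$ for $f\circ h$. So $O$ is marked for $f\circ h$. Since $\varepsilon$ was arbitrary, $O\subset\Sigma^*(f)$. By Step 2, the class containing $O$ and $\omega(x)$ is hyperbolic.

A hyperbolic chain recurrence class is a basic set. There are only countably many such classes, since each contains a periodic orbit. Their stable sets cover almost all of $U$, so one of these stable sets meets $U$ in a set of positive area. By (T5), the corresponding class is a hyperbolic attractor. This contradicts (13) and proves Theorem A. ∎
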